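# Local contractibility of spaces of cell-like maps and approximate fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact topological manifold. We prove that the closure of its homeomorphism group in the space of self-maps of $M$ is locally contractible. For closed $M$, this closure is the space of cell-like self-maps. Haver obtained the result for closed surfaces in 1974. The proof is a torus trick that uses neither inverse maps nor the Schoenflies theorem; radial crushes replace both. The same argument shows that the space of approximate fibrations over a closed manifold is locally contractible at every limit of bundle projections. Over the circle, it is locally contractible at every point.

## 1. Introduction

Our starting point is a fundamental theorem on topological manifolds [2, 6]. Write $H(M)$ for the homeomorphism group of a compact manifold $M$, with the supremum metric.

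**Theorem (Černavskiĭ, Edwards–Kirby).** *The group $H(M)$ is locally contractible.*

Let $\overline H(M)$ be the closure of $H(M)$ in the space of all maps $M\to M$. When $M$ is closed, its elements are exactly the cell-like maps (see Section 2.3). One is led to ask:

> *Does local contractibility survive the passage from $H(M)$ to $\overline H(M)$?*

Haver [7] proved that $\overline H(M)$ is homogeneous and has a property he called weak local contractibility. He obtained local contractibility itself for closed surfaces. Later, Hughes [9, 10] studied approximate fibrations, which include cell-like maps, on compact Hilbert cube manifolds and on closed manifolds of dimension $>4$. He proved that they form spaces that are locally $k$-connected for every $k$. Local $k$-connectedness deforms finite-dimensional families, whereas the question asks for one deformation of an entire neighborhood. We know of no later progress on it.

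The answer is affirmative in every dimension.

**Theorem 1.1 (Main Theorem).** *Let $M$ be a compact manifold, possibly with boundary. For every $\epsilon>0$ there exists $\delta>0$ such that each $\delta$-ball in $\overline H(M)$ contracts inside the concentric $\epsilon$-ball.*

The proof is distributed as follows. Theorem 3.1 wraps a map around a torus and unwraps it. Two applications of it straighten a map over a handle (Theorem 4.1). Induction over handles gives Theorem 1.2 below, and Section 6 deduces the Main Theorem from the case where the fiber is a point.

Let $\pi:E\to B$ be a fiber bundle whose fiber is a compact ANR and whose base is a manifold with a chosen metric. For an open set $O\subseteq B$, let $\mathcal A_\delta(O)$ be the space of approximate fibrations $E\to B$ that are $\delta$-close to $\pi$ and agree with $\pi$ on $\pi^{-1}(O)$.

**Theorem 1.2 (Deformation).** *Let $B$ be a manifold without boundary, and let $O\subseteq B$ be open with compact complement. For every $\epsilon>0$ there exist $\delta>0$ and a compact set $B_0\subseteq B$ such that, for every such bundle $\pi$, the space $\mathcal A_\delta(O)$ contracts to $\pi$ inside $\mathcal A_\epsilon(B\setminus B_0)$.*

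The constant $\delta$ does not depend on the bundle. Hence, for closed $B$, the space of approximate fibrations $E\to B$ is locally contractible at every uniform limit of such bundle projections. Over the circle no bundle is needed.

**Theorem 1.3.** *For every $\epsilon>0$ there exists $\delta>0$ such that, for every compact ANR $M$, each $\delta$-ball in the space of approximate fibrations $M\to S^1$ contracts inside the concentric $\epsilon$-ball.*

Theorem 1.3 is proved in Section 7. We do not treat arbitrary approximate fibrations over bases of higher dimension.

The Edwards–Kirby argument meets two obstacles in $\overline H(M)$. It fills the puncture of a torus by a canonical Schoenflies theorem, and it produces isotopies by composing with inverses. Neither tool applies to maps that are not injective.

We get around both with an idea of Hughes and Khan [11]. In their equivariant sucking theorem, a map lacks fine control near one point. They do not repair it there: they compose with a *radial crush*, after which the defect is invisible. Here a crush fills the puncture (Section 3). A crush also joins any two approximate fibrations that differ only over a ball (Section 4), and crushes of intervals splice two maps to the circle (Section 7). The torus trick is Kirby's [12] and the handle induction follows Edwards–Kirby [6]. Applying a handle lemma twice, with an inversion in between, is Siebenmann's device [16].

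A simple example shows that the straight-line homotopy is of no use. Let $h$ be a homeomorphism of $\mathbb R^2$, supported in a tiny disc, that equals $\mathrm{diag}(-3,-\frac13)$ near the origin. Then $f=\frac12(h+\mathrm{id})$ is an orientation-reversing local homeomorphism at the origin. If $f^{-1}(0)$ were connected, it would be $\{0\}$, and $f$ would have degree $-1$. But $f$ has degree $1$, so it is not cell-like.

## 2. Preliminary notions

All ANRs and manifolds are locally compact, separable, and metrizable. We write $|\cdot|$ for the supremum norm on Euclidean spaces and for the induced distance on tori. Two maps are *$\delta$-close* if their supremum distance is less than $\delta$. A *chart* in an $n$-manifold is an open subset identified with $\mathbb R^n$.

### 2.1 Approximate fibrations

A proper map $g:X\to Y$ of ANRs is an *approximate fibration* if, for each open cover $\mathcal U$ of $Y$, every homotopy lifting problem has a solution up to $\mathcal U$-closeness. We use the following standard facts [3, 4, 5, 13].

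**Proposition 2.1.**

1. *A proper map of ANRs is an approximate fibration if and only if it is one over each member of an open cover of the target.*
2. *Cell-like maps of ANRs, bundle projections with compact fiber, and composites of approximate fibrations are approximate fibrations.*
3. *An approximate fibration between manifolds that is a homotopy equivalence is cell-like.*

**Lemma 2.2.** *Let $g:X\to Y$ be an approximate fibration, and let $U\subseteq U'$ be open subsets of $Y$ whose inclusion is a weak homotopy equivalence. Then so is $g^{-1}(U)\subseteq g^{-1}(U')$.*

*Proof.* Let $u:(D^j,S^{j-1})\to(g^{-1}U',g^{-1}U)$ be a map. Deform $gu$ into $U$, within $U'$ and rel $S^{j-1}$. By compactness, a sufficiently accurate lift is a homotopy of pairs that deforms $u$ into $g^{-1}U$. ∎

### 2.2 Recognition from fibers

**Definition 2.3.** Fix a map $r:X\to F$. A compact set $Z\subseteq X$ is **$F$-like** if it has arbitrarily small open neighborhoods $N$ such that $r:N\to F$ is a weak homotopy equivalence.

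When $X$ lies in a product with factor $F$, the map $r$ is the projection.

**Lemma 2.4.** *A proper map $g:X\to Y$ of ANRs whose fibers are all $F$-like is an approximate fibration.*

*Proof.* We apply the movability criterion of Coram–Duvall [5]. It suffices that every fiber have arbitrarily small neighborhoods $V\subseteq U$ with this property: for each fiber $Z\subseteq V$ and each $i$, the $i$-th shape group of $Z$ maps isomorphically onto the image of $\pi_i(V)\to\pi_i(U)$.

Take $U=V=N$ as in Definition 2.3. A fiber $Z\subseteq N$ has a basis of neighborhoods $N'$ as in that definition, and each inclusion $N'\subseteq N$ is a weak equivalence. So the criterion holds. ∎

**Lemma 2.5.** *Let $\{N_s\}$ be a nested basis of open neighborhoods of a compact set $Z$, with all inclusions weak equivalences. Suppose $N_s\subseteq P\subseteq N_{s'}\subseteq P'$ for some $s,s'$, where $r$ is a weak equivalence on $P$ and on $P'$. Then $Z$ is $F$-like.*

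*Proof.* The inclusions $N_s\subseteq N_{s'}$ and $P\subseteq P'$ are weak equivalences. By the two-out-of-six property, so is $N_s\subseteq P$. Hence $r$ is a weak equivalence on $N_s$, and therefore on every member of the basis. ∎

**Lemma 2.6.** *Let $\mathbb R^n\subseteq B$ be a chart and $K\subseteq\mathbb R^n$ a compact set. There exists $\delta>0$ with the following property. If $\pi$ is a bundle with a trivialization $\pi^{-1}(\mathbb R^n)=F\times\mathbb R^n$, and $g$ is an approximate fibration $\delta$-close to $\pi$, then the fibers of $g$ over $K$ are $F$-like.*

*Proof.* For $b\in K$, let $C_s$ be the open cube of radius $s$ about $b$. For small $\delta$, uniformly in $b$,
$$g^{-1}(C_1)\subseteq F\times C_2\subseteq g^{-1}(C_3)\subseteq F\times C_4 .$$
Apply Lemmas 2.2 and 2.5 to the sets $g^{-1}(C_s)$ with $0<s\le3$. ∎

### 2.3 Cell-like approximation

A uniform limit of homeomorphisms of a compact manifold is cell-like [13]. In the other direction we use the following theorem.

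**Theorem 2.7.** *Let $f:M\to N$ be a proper cell-like map between $n$-manifolds without boundary. For each open cover $\mathcal U$ of $N$, there is a homeomorphism $\mathcal U$-close to $f$.*

For $n\ge5$ this is due to Siebenmann [16], and for $n=4$ to Quinn [15]. For $n=3$ it follows from Armentrout's theorem [1, 16] and the Poincaré conjecture [14]. For $n\le2$ it is classical; see [13, 16].

### 2.4 Radial crushes

Let $Q\subset\operatorname{int}Q'$ be concentric boxes in a chart. The **radial crush** $\kappa$ of $Q$ in $Q'$ collapses $Q$ to its center. It maps $Q'\setminus Q$ radially and homeomorphically onto $Q'$ minus the center, and it is the identity off $Q'$. There is a homotopy $\kappa_s$ from $\kappa_0=\mathrm{id}$ to $\kappa_1=\kappa$ in which $\kappa_s$ is a homeomorphism supported in $Q'$ for each $s<1$.

## 3. Wrapping up with a crushed puncture

*Throughout Sections 3 and 4, fix a chart $\mathbb R^n=\mathbb R^k\times\mathbb R^m\subseteq B$ with coordinates $(t,z)$. For a bundle $\pi$ with compact ANR fiber $F$, fix a trivialization $\pi^{-1}(\mathbb R^n)=F\times\mathbb R^n$. No constant will depend on $\pi$, $F$, or the trivialization.*

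Write $\{|t|\ge1\}$ for the indicated subset of the chart; it is empty if $k=0$. Projections that forget the factor $F$ are denoted $\mathrm{pr}$.

**Theorem 3.1.** *Suppose $m\ge1$. For every $\eta>0$ there exist $\delta>0$ and a continuous operator $W$ with the following properties. It is defined on the approximate fibrations $g:E\to B$ that are $\delta$-close to $\pi$ and equal $\pi$ on $F\times\{|t|\ge1\}$. Its value is an approximate fibration $Wg:F\times\mathbb R^n\to\mathbb R^n$ such that:*

1. *$Wg$ is $\eta$-close to $\mathrm{pr}$;*
2. *$Wg=g$ on $F\times\mathbb R^k\times[-2,2]^m$;*
3. *$Wg=\mathrm{pr}$ wherever $|t|\ge2$ or $|z|\ge3$.*

We lift $g$ to a punctured torus, crush the puncture, pass to the universal cover, and compress. The proof is completed at the end of the section.

### 3.1 Lifting to the punctured torus

Let $e:\mathbb R^m\to T^m=\mathbb R^m/8\mathbb Z^m$ be the covering map, and put $z_0=e(4,\dots,4)$. An open parallelizable $m$-manifold immerses in $\mathbb R^m$ [8]. So, as in [12], there is a smooth immersion $\alpha:T^m\setminus\{z_0\}\to\mathbb R^m$. After composing with diffeomorphisms of the source and target, we may assume $\alpha e=\mathrm{id}$ on $[-3,3]^m$.

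Put $X=\mathbb R^k\times T^m$ and $\iota=\mathrm{id}\times\alpha$. For $0<s\le1$, define the box
$$H_s=\{(t,z)\in X : |t|\le1+s,\ |z-z_0|\le s\}.$$
Its center is $x_0=(0,z_0)$.

The set $A=\{|t|\le2,\ |z-z_0|\ge\frac18\}\subseteq X$ is compact. Give the domain of $\iota$ the Riemannian metric pulled back from $\mathbb R^n$. There is $\lambda>0$ such that $\iota$ maps the $\lambda$-ball about each point of $A$ isometrically onto a Euclidean ball.

For small $\delta$ and $(f,x)\in F\times A$, let $\hat g(f,x)$ be the point of the $\lambda$-ball about $x$ that $\iota$ sends to $g(f,\iota x)$. Where $|t|\ge1$, put $\hat g(f,x)=x$. The two definitions agree on the overlap, and they give a map
$$\hat g:F\times(X\setminus H_{1/8})\longrightarrow X .$$
It depends continuously on $g$, and its distance from $\mathrm{pr}$ tends to $0$ with $\delta$. We require this distance to be less than $\frac1{100}$.

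**Lemma 3.2.** *For small $\delta$, the map $\hat g$ is proper over $X\setminus H_{1/4}$ and has $F$-like fibers there. In particular, it is an approximate fibration over $X\setminus H_{1/4}$.*

*Proof.* Properness follows from the distance estimate. Let $w=(t,z)\notin H_{1/4}$. If $|t|>\frac54$, then the fiber over $w$ is $F\times\{w\}$.

Otherwise $|z-z_0|>\frac14$. For small $\delta$, uniformly in such $w$, both $\hat g^{-1}(w)$ and $g^{-1}(\iota w)$ lie over small balls that $\iota$ identifies, and $\mathrm{id}_F\times\iota$ carries the first fiber onto the second. The second is $F$-like by Lemma 2.6, hence so is the first. Now apply Lemma 2.4. ∎

### 3.2 Crushing the puncture

Let $\kappa:X\to X$ be the radial crush of $H_{1/2}$ in $H_{3/4}$. Define
$$\bar g:F\times X\longrightarrow X,\qquad
\bar g=\begin{cases}\kappa\hat g&\text{off }F\times H_{1/4},\\ x_0&\text{on }F\times H_{3/8}.\end{cases}$$
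On the overlap, $\hat g$ takes values in $H_{1/2}$, so the formulas agree. The distance from $\bar g$ to $\kappa\circ\mathrm{pr}$ tends to $0$ with $\delta$.

**Lemma 3.3.** *Every fiber of $\bar g$ is $F$-like.*

*Proof.* The fiber over $w\ne x_0$ is the fiber of $\hat g$ over the point $\kappa^{-1}(w)\notin H_{1/2}$, so Lemma 3.2 applies.

The fiber over $x_0$ has the basis of open neighborhoods
$$N_s=(F\times H_{3/8})\cup\hat g^{-1}(\operatorname{int}H_s),\qquad \tfrac12<s<1 .$$
Let $S_s$ be the open shell $\operatorname{int}H_s\setminus H_{1/2}$. For $s<s'$ we have
$$N_{s'}=N_s\cup\hat g^{-1}(S_{s'}),\qquad N_s\cap\hat g^{-1}(S_{s'})=\hat g^{-1}(S_s).$$
By Lemmas 3.2 and 2.2, the inclusion $\hat g^{-1}(S_s)\subseteq\hat g^{-1}(S_{s'})$ is a weak equivalence. The displayed union is a homotopy pushout, so $N_s\subseteq N_{s'}$ is a weak equivalence too. Finally,
$$N_{0.6}\subseteq F\times\operatorname{int}H_{0.7}\subseteq N_{0.8}\subseteq F\times\operatorname{int}H_{0.9},$$
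and Lemma 2.5 applies. ∎

### 3.3 Unwrapping

*Proof of Theorem 3.1.* Fix a radial homeomorphism
$$\gamma:\mathbb R^n\to(-3,3)^n$$
that is the identity on $[-\frac52,\frac52]^n$ and satisfies $|\gamma(x)|\le|x|$. It is uniformly continuous. Moreover $|\gamma(x)-\gamma(x')|\to0$ as $|x|\to\infty$ with $|x-x'|\le1$. Choose $\eta'<\frac12$ so that $\gamma$ takes $\eta'$-close points to $(\eta/2)$-close points.

First, we bring $\bar g$ close to the projection. Choose $s<1$ so that the homeomorphism $\Theta=\kappa_s$ is $(\eta'/2)$-close to $\kappa$. Take $\delta$ so small that $\bar g$ is $(\eta'/2)$-close to $\kappa\circ\mathrm{pr}$. Then
$$g^\sharp=\bar g\circ(\mathrm{id}_F\times\Theta^{-1})$$
is $\eta'$-close to $\mathrm{pr}$ and has $F$-like fibers. It equals $\hat g$ off $F\times H_{0.8}$. In particular, it equals $\mathrm{pr}$ where $|t|\ge2$.

Second, let $\tilde g:F\times\mathbb R^n\to\mathbb R^n$ be the lift of $g^\sharp$ that is $\eta'$-close to $\mathrm{pr}$. The covering map identifies its fibers, together with neighborhoods, with those of $g^\sharp$. So they are $F$-like. We have $\tilde g=\mathrm{pr}$ where $|t|\ge2$. Since $\alpha e=\mathrm{id}$ on $[-3,3]^m$, we also have $\tilde g=g$ where $|z|\le2$.

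Third, define
$$Wg=\begin{cases}\gamma\circ\tilde g\circ(\mathrm{id}_F\times\gamma^{-1})&\text{on }F\times(-3,3)^n,\\ \mathrm{pr}&\text{elsewhere.}\end{cases}$$
The behavior of $\gamma$ at infinity makes $Wg$ continuous, and property (1) holds by the choice of $\eta'$. Property (3) holds because $\gamma^{-1}$ does not decrease $|t|$. On $F\times[-2,2]^n$ we have $Wg=\tilde g=g$, which together with (3) gives (2).

The map $Wg$ is proper. Its fibers over the open cube correspond to fibers of $\tilde g$, and every other fiber has the form $F\times\{b\}$. By Lemma 2.4, it is an approximate fibration.

The maps $\iota,\kappa,\Theta,\gamma$ were chosen independently of $g$, and each step is continuous in the supremum metric. Hence $W$ is continuous. ∎

## 4. Straightening over a handle

Theorem 3.1 keeps a map near the core of the handle and makes it standard far away. We now obtain the reverse, together with a homotopy. Put
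$$K=[-4,4]^k\times[-\tfrac12,\tfrac12]^m,\qquad L=[-5,5]^k\times[-1,1]^m .$$
For an open set $O\subseteq B$ containing $\{|t|\ge1\}$, define
$$O'=(O\setminus K)\cup\big(\mathbb R^k\times(-\tfrac13,\tfrac13)^m\big).\tag{4.1}$$

**Theorem 4.1.** *Suppose the chart has diameter less than $\epsilon_0$ in $B$. For every $\eta>0$ there exist $0<\delta<\eta$ and a continuous map*
$$S:\mathcal A_\delta(O)\to\mathcal A_\eta(O')$$
*that is homotopic to the inclusion inside $\mathcal A_{\eta+\epsilon_0}(O\setminus[-11,11]^n)$.*

*Proof.* First, we construct $Sg$. If $m=0$, put $Sg=\pi$ on $F\times\mathbb R^n$ and $Sg=g$ elsewhere.

Suppose $m\ge1$. Let $S^m=\mathbb R^m\cup\{\infty\}$, and let $j(z)=z/|z|^2$ be the inversion that exchanges $0$ and $\infty$. Extend $Wg$ by the projection to an approximate fibration
$$G_1:F\times\mathbb R^k\times S^m\to\mathbb R^k\times S^m .$$
It equals $\mathrm{pr}$ where $|t|\ge2$. So we may apply Theorem 3.1 to $G_1$, with base $\mathbb R^k\times S^m$ and chart $(t,z)\mapsto(2t,jz)$. Extend the result by the projection over $\mathbb R^k\times\{0\}$.

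This gives an approximate fibration $G_2$ over $\mathbb R^k\times S^m$. In the original coordinates,
$$G_2=G_1\ \text{ where }|z|\ge\tfrac12,\qquad G_2=\mathrm{pr}\ \text{ where }|z|\le\tfrac13\text{ or }|t|\ge4 .$$
Choose the constants for the second application of Theorem 3.1 before those for the first. Then $G_2$ is as close to $\mathrm{pr}$ as we wish, and it depends continuously on $g$.

We have $G_2=g$ where $\frac12\le|z|\le2$. Define
$$Sg=\begin{cases}G_2&\text{on }F\times\mathbb R^k\times[-2,2]^m,\\ g&\text{elsewhere.}\end{cases}$$

Second, we verify the properties of $Sg$, for every $m$. It equals $g$ off $F\times K$, and it equals $\pi$ on $\pi^{-1}(O')$. For small $\delta$ it is $\eta$-close to $\pi$, and both $g$ and $Sg$ carry $F\times K$ into $L$. Thus, over $B\setminus L$, the map $Sg$ coincides with $g$. For small $\delta$, over a neighborhood of $L$ it coincides with $G_2$, or with $\pi$ if $m=0$. By Proposition 2.1(1), it is an approximate fibration.

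Third, we construct the homotopy. Let $\rho$ be the radial crush of $L$ in $[-10,10]^n$, with its homotopy $\rho_s$. The maps $g$ and $Sg$ differ only on $F\times K$, where both take values in $L$. Therefore
$$\rho\circ g=\rho\circ Sg .$$
Follow the path $\rho_s\circ g$, and then the reverse of the path $\rho_s\circ Sg$. Both consist of approximate fibrations, by Proposition 2.1(2), and both depend continuously on $g$. They stay within $\eta+\epsilon_0$ of $\pi$. For small $\delta$ they agree with $g$ off $F\times[-11,11]^n$. ∎

The last homotopy need not be small compared with the handle. This causes no difficulty, because the next handle is applied only to its endpoint $Sg$.

## 5. Piecing together handles

We do not assume that $B$ has a handle decomposition. The following lemma provides a substitute.

**Lemma 5.1.** *Let $O\subseteq B$ be open with compact complement, and let $\epsilon_0>0$. There are open sets $O=O_0,O_1,\dots,O_\ell=B$ and charts $\mathbb R^{k_i}\times\mathbb R^{m_i}$ of diameter less than $\epsilon_0$ such that $O_{i-1}$ contains the subset $\{|t|\ge1\}$ of the $i$-th chart, and $O_i$ is obtained from $O_{i-1}$ by (4.1).*

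*Proof.* Write $B=P\cup D_1\cup\dots\cup D_N$, where $P\subseteq O$ is closed and each $D_j$ is a compact subset of a chart of diameter less than $\epsilon_0$. It suffices to show how to pass from an open neighborhood $U$ of a closed set $P$ to one of $P\cup D$, for one such compact set $D$.

Triangulate the chart containing $D$ linearly, so finely that every simplex meeting both $D$ and $P$ lies in $U$. Let $\mathcal K$ be the finite complex generated by the simplices that meet $D$. Enlarge $P$ by the simplices of $\mathcal K$ that lie in $U$. We add the remaining simplices one at a time, in order of dimension, updating $P$ and $U$ after each.

Let $\sigma$ be the next simplex, of dimension $k$. Then $\partial\sigma\subseteq P\subseteq U$, and the interior of $\sigma$ misses $P$. Choose an open $k$-disc $\Delta$, with compact closure in the interior of $\sigma$, and identify it with $\mathbb R^k$. Do this so that the closure of $\sigma\setminus[-1,1]^k$ lies in $U$.

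The product of $\Delta$ with a sufficiently small open normal cube is a chart $\mathbb R^k\times\mathbb R^{n-k}$ that misses $P$ and satisfies $\{|t|\ge1\}\subseteq U$. The set $U'$ of (4.1) contains $P$ and $\sigma\setminus\Delta$, since these miss the chart. It also contains $\Delta=\mathbb R^k\times\{0\}$. So it is a neighborhood of $P\cup\sigma$. ∎

*Proof of Theorem 1.2.* Apply Lemma 5.1 with $\epsilon_0=\epsilon/2$. Let $B_0$ be the union of $B\setminus O$ and the cubes $[-11,11]^n$ of the $\ell$ charts. The bundle $\pi$ is trivial over each chart.

Put $\delta_\ell=\epsilon/2$. Working backwards, let $\delta_{i-1}<\delta_i$ be given by Theorem 4.1 for the $i$-th chart and $\eta=\delta_i$. We obtain maps
$$\mathcal A_{\delta_0}(O_0)\to\mathcal A_{\delta_1}(O_1)\to\cdots\to\mathcal A_{\delta_\ell}(B)=\{\pi\}.$$
Each is homotopic to the inclusion inside $\mathcal A_\epsilon(B\setminus B_0)$. Concatenate these homotopies and put $\delta=\delta_0$. ∎

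## 6. Limits of homeomorphisms

*Proof of Theorem 1.1.* Right composition with a homeomorphism is an isometry of $\overline H(M)$, and every point of $\overline H(M)$ is arbitrarily close to a homeomorphism. It therefore suffices to show that a small ball about the identity contracts inside a prescribed one.

First, suppose $M$ is closed. Elements of $\overline H(M)$ are cell-like, hence approximate fibrations. Apply Theorem 1.2 with $B=E=M$, $\pi=\mathrm{id}$ and $O=\varnothing$. The resulting contraction runs through approximate fibrations homotopic to the identity. These are cell-like by Proposition 2.1(3), and they lie in $\overline H(M)$ by Theorem 2.7.

Second, suppose $\partial M\ne\varnothing$. We deform maps so that they become the identity on a collar. For $0\le\tau\le2$, attach an external collar:
$$M_\tau=M\cup(\partial M\times[0,\tau]).$$
An internal collar gives a continuous family of homeomorphisms $c_\tau:M_\tau\to M$ with $c_0=\mathrm{id}$.

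Let $g\in\overline H(M)$ be near the identity. Then $g|\partial M\in\overline H(\partial M)$. The closed case gives a path $g_s$ in $\overline H(\partial M)$ from $g_0=g|\partial M$ to $g_1=\mathrm{id}$. It depends continuously on $g$, and it stays as near the identity as we wish. Put $g_s=\mathrm{id}$ for $s\ge1$, and extend $g$ over the external collar by
$$g^+(x,s)=(g_s(x),s).$$

The restriction of $g^+$ to $M_\tau$ is a limit of homeomorphisms. To see this, choose $h\in H(M)$ close to $g$. Subdivide the path $g_s$ finely and approximate its vertices by homeomorphisms, beginning with $h|\partial M$. Join consecutive ones by small isotopies. These exist because $H(\partial M)$ is locally contractible and its metric is right invariant. The resulting isotopy extends $h$ over the collar and approximates $g^+$.

Thus $c_\tau g^+c_\tau^{-1}$, for $0\le\tau\le2$, is a path in $\overline H(M)$ that starts at $g$ and depends continuously on $g$. By compactness of the family $c_\tau$, it stays as near the identity as we wish. Its endpoint is the identity on the fixed collar $c_2(\partial M\times[1,2])$.

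Third, when $g$ is sufficiently near the identity, this endpoint restricts to a proper cell-like self-map of $\operatorname{int}M$. Apply Theorem 1.2 with
$$B=E=\operatorname{int}M,\qquad \pi=\mathrm{id},\qquad O=c_2(\partial M\times(1,2)).$$
The contraction runs through cell-like maps that are the identity off a fixed compact set. Extend them by the identity on $\partial M$. Apply Theorem 2.7 with a cover of $\operatorname{int}M$ whose mesh tends to zero at $\partial M$. The approximating homeomorphisms extend by the identity over $\partial M$, so the contraction lies in $\overline H(M)$. ∎

## 7. Splicing over the circle

*Throughout Section 7, $M$ is a compact ANR and $S^1=\mathbb R/\mathbb Z$.*

With one direction of control, no torus is needed. We crush alternate intervals of the target, so that two nearby approximate fibrations never vary at the same place.

Let $\lambda=1/N$ for a positive integer $N$, and put $\delta=\lambda/16$. Define a continuous nondecreasing function $\phi:\mathbb R\to\mathbb R$ by
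$$\phi(t)=\min(4t,\lambda)\ \text{ on }[0,\lambda],\qquad \phi(t+\lambda)=\phi(t)+\lambda .$$
Put $\psi(t)=\phi(t-\lambda/2)+\lambda/2$. Both functions are $\lambda$-close to the identity. Let $I_j=[j\lambda/2,\ j\lambda/2+\lambda/4]$. Then $\phi$ increases only on the $I_j$ with $j$ even, and $\psi$ only on those with $j$ odd.

Let $p,q:M\to S^1$ be $\delta$-close approximate fibrations. On the infinite cyclic cover $\overline M$ induced by $p$, they lift to $\delta$-close approximate fibrations $\bar p,\bar q:\overline M\to\mathbb R$.

**Lemma 7.1.** *For $0<s<1$, the map $h=(1-s)\phi\bar p+s\psi\bar q$ is an approximate fibration.*

*Proof.* Put $\theta=(1-s)\phi+s\psi$. Let $u_j=\bar p$ for even $j$, and $u_j=\bar q$ for odd $j$.

If $u_j(x)\in I_j$, then the other lift lies within $\delta$ of $I_j$, where its summand is constant. Hence $h(x)=\theta(u_j(x))$. By monotonicity, $h(x)\ge\theta(\max I_j)$ when $u_j(x)$ lies to the right of $I_j$, and $h(x)\le\theta(\min I_j)$ when it lies to the left.

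Let $a<b$. Put $a'=\max\theta^{-1}(a)\in I_j$ and $b'=\min\theta^{-1}(b)\in I_l$. Then $a'<b'$, and the preceding paragraph gives
$$h^{-1}(a,b)=\{u_j>a'\}\cap\{u_l<b'\}.$$
We claim that this set includes into $\overline M$ by a weak equivalence. If $u_j=u_l$, the claim is Lemma 2.2.

Otherwise $b'-a'\ge\lambda/4>2\delta$, and so
$$\{u_j>a'\}=h^{-1}(a,b)\cup\{u_l>b'-\delta\}.$$
The two open sets on the right meet in $u_l^{-1}(b'-\delta,b')$. By Lemma 2.2, this intersection includes into $\{u_l>b'-\delta\}$ by a weak equivalence. Hence $h^{-1}(a,b)\subseteq\{u_j>a'\}$ is a weak equivalence. So is $\{u_j>a'\}\subseteq\overline M$, again by Lemma 2.2. This proves the claim.

The map $h$ is proper, since it is a bounded distance from $\bar p$. By the claim, its fibers are $\overline M$-like with respect to $r=\mathrm{id}$. Apply Lemma 2.4. ∎

*Proof of Theorem 1.3.* Choose $\lambda<\epsilon/2$. Join $\bar p$ to $\bar q$ by the three straight segments
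$$\bar p\ \longrightarrow\ \phi\bar p\ \longrightarrow\ \psi\bar q\ \longrightarrow\ \bar q .$$
The first and last consist of composites of $\bar p$ or $\bar q$ with proper monotone surjections of $\mathbb R$. These are approximate fibrations by Proposition 2.1(2). The middle segment is covered by Lemma 7.1.

Every map on the path commutes with the covering translation. By Proposition 2.1(1), the path descends to a path of approximate fibrations $M\to S^1$. It stays within $\lambda+\delta<\epsilon$ of $p$ and depends continuously on $q$. Its reverse contracts the $\delta$-ball about $p$ to $p$. ∎
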